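\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\tr}{tr}
\def\E{\mathbb E}
\def\Ot{\widetilde O}
\def\cP{\mathcal P}

\title{Asymptotic enumeration of commutative loops and one-factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the number of commutative loops of order $n$, up to isomorphism, to
within a factor $1+o(1)$. For odd $n$ this amounts to counting the
one-factorizations of the complete graph $K_{n+1}$, whose number was known to
within a factor $e^{o(n^2)}$. For even $n$ there is an extra exponential
factor, governed by the root of $\omega\tanh\omega=1$. The proof rests on a
zero-free disc for hafnians, polynomial interpolation in the degree, and
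entropy.
\end{abstract}

\maketitle

\section{Introduction}\label{Sc:Intro}

A \emph{loop} is a set with a multiplication that has a neutral element and in
which the equations $ax=b$ and $ya=b$ are uniquely solvable. A commutative loop
on $\{1,\dots,n\}$ with neutral element $1$ is the same thing as a symmetric
latin square with first row $1,\dots,n$. Let $L(n)$ be the number of these
squares, and $\mathcal C(n)$ the number of isomorphism classes of commutative
loops of order $n$.

A \emph{one-factorization} of a graph is a partition of its edges into perfect
matchings. For even $n$, let $F(n)$ be the number of one-factorizations of the
complete graph $K_n$ on labelled vertices.

Daly and Vojt\v{e}chovsk\'y \cite{DV} counted nilpotent loops of small order,
and gave an asymptotic formula for the orders $2q$, $q$ a prime. Their loops
are central extensions, so the multiplication tables are parametrized by
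cocycles. Our aim is an asymptotic formula for a class that has no such
parametrization, the class of all commutative loops.

\begin{theorem}\label{Th:F}
As $n\to\infty$ through even integers,
\[
 F(n)\sim 2^{n/2-1}\,e^{n/4-2/3}\,\frac{((n-1)!)^{n-1}}{(n-1)^{n(n-1)/2}}.
\]
\end{theorem}

\begin{theorem}\label{Th:L}
Let $\omega=1.19967\ldots$ be the positive root of $\omega\tanh\omega=1$. Then
$\mathcal C(n)\sim L(n)/(n-1)!$ and
\[
 L(n)\sim\gamma_n\,2^{(n-1)/2}\,e^{n/4-5/12}\,\frac{(n!)^n}{n^{n(n+1)/2}},
\]
where $\gamma_n=1$ for odd $n$, and
$\gamma_n=\sqrt{2/(\pi n)}\;\omega^{-1}e^{\omega^2/4}(\sinh\omega)^n$ for even
$n$.
\end{theorem}

The proof also describes the typical objects.

\begin{theorem}\label{Th:Random}
Fix $\varepsilon>0$ and let $n\to\infty$ through even integers.
\begin{enumerate}
\item[(i)] If $\varepsilon n\le d\le(1-\varepsilon)n$, then almost all
$d$-regular graphs on $n$ labelled vertices have
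$(1+o(1))\,2^{(d-1)/2}e^{(d-1)/4-d/(6n)}(d!)^{n-1}d^{-nd/2}$
one-factorizations.
\item[(ii)] If $k\le(1-\varepsilon)n$, then the first $k$ factors of a uniformly
random ordered one-factorization of $K_n$ are within $o(1)$, in total variation,
of a uniformly random $k$-tuple of disjoint perfect matchings.
\end{enumerate}
\end{theorem}

The argument runs as follows.

\S\ref{Sc:Hosts}. A symmetric latin square splits the all-ones matrix into
symmetric permutation matrices, which we call layers. We remove the layers one
at a time. What remains at a given moment is called a host.

\S\ref{Sc:Zeros}. The number of perfect matchings of a regular expander of
polynomial degree is, up to a negligible error, the exponential of a polynomial
of bounded degree in its normalized adjacency matrix.

\S\ref{Sc:Dense}. In a dense host we evaluate this polynomial with error
$o(1/n)$. One term, a signed count of triangles, is not controlled by
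quasirandomness.

\S\ref{Sc:Greedy}. A martingale controls the triangles. This counts all
sequences of at most $(1-\varepsilon)n$ layers.

\S\ref{Sc:Sparse}. If the layers are exchangeable, the expected value of the
polynomial of \S\ref{Sc:Zeros} on the sum of $d$ layers is a polynomial in
$1/d$. We estimate it for bounded $d$ and for $d$ of order $n$, and interpolate.

\S\ref{Sc:Second}. The last $n^{1/100}$ layers are handled by a second moment.

\S\ref{Sc:Count}. Entropy now gives sharp upper bounds on the number of
decompositions. For a random dense host the upper bound agrees with the mean,
which is known from \S\ref{Sc:Greedy}. Hence almost every host attains it.
Applying this to a host and to its complement gives the lower bound. We never
have to complete a given partial decomposition.

\S\ref{Sc:Enumeration}. We deduce the three theorems and compare them with the
known counts.

\S\ref{Sc:Remarks}. Earlier work and the sources of the methods are discussed
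last.

\section{Hosts and layers}\label{Sc:Hosts}

Until \S\ref{Sc:Enumeration}, $n$ is even and large. Fix $0<c\le1/10$ and put
\[
 m=\lfloor cn\rfloor,\qquad d_0=\lfloor n^{1/100}\rfloor .
\]
The symbol $\Ot$ hides a fixed power of $\log n$. All estimates are uniform in
the hosts and type sequences defined below. For a matrix $M$, we write $\|M\|$
for the operator norm, $\|M\|_F$ for the Frobenius norm, $\|M\|_\infty$ for the
largest absolute row sum, and $M^\circ$ for $M$ with its diagonal set to zero.
The all-ones matrix is $J$. For symmetric $M$, the \emph{hafnian} $\haf M$ is
the sum, over all perfect matchings of the index set, of the products of the
corresponding entries. It does not involve the diagonal.

A \emph{host} is a symmetric $n\times n$ zero-one matrix $A$ with constant row
sum $d$, its \emph{degree}. Hosts of trace $0$ are regular graphs. With a host
we associate
\[
 \ell=\tr A,\quad p=d/n,\quad B=A-pJ,\quad W=B/d,\quad X(A)=\tr\,(B^\circ)^3 .
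\]
A \emph{layer} is a host of degree $1$. Its \emph{type} is its trace, an even
number. Let $N_j(A)$ be the number of layers $\Pi\le A$ of type $j$. For a
regular graph $G$, let $f(G)$ be the number of its ordered one-factorizations.

Let $A_0$ be either $J-I$ or $J$, and let $D$ be its degree. A \emph{type
sequence} is a sequence $\tau=(j_1,\dots,j_k)$, $k\le D$, of even nonnegative
integers with sum at most $\tr A_0$. Let $\Omega_\tau$ be the set of sequences
$(\Pi_1,\dots,\Pi_k)$ of layers of these types whose sum is at most $A_0$. The
host $A_i=A_0-\Pi_1-\dots-\Pi_i$ has degree $D-i$ and trace
$\ell_i=\tr A_0-j_1-\dots-j_i$. Put
\[
 w_\tau=\prod_{i=1}^k\binom{\ell_{i-1}}{j_i}e^{j_i^2/(4n)},\qquad
 s_\tau=\sum_{i:\;j_i>\log^2n}j_i .
\]
Neither $|\Omega_\tau|$ nor $w_\tau$ depends on the order of the types. We call
$\tau$ \emph{tame} if $s_\tau=0$, and \emph{complete} if $k=D$ and $\ell_k=0$.
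A complete sequence has at least $n/2$ zero entries.

Define $\kappa=-\frac12\log2-\frac14$ and
\[
 \Psi(d,\ell)=d\Bigl(\frac{\log2}2+\frac14-\frac1{6n}\Bigr)+n\log d!
 -\frac{nd+\ell}2\log d-\frac{\ell^2}{4nd}.
\]
We write $\Psi(d)=\Psi(d,0)$, and $\Psi(A)=\Psi(d,\ell)$ for a host $A$.
Sections \ref{Sc:Zeros}--\ref{Sc:Count} prove the following.

\begin{theorem}\label{Th:Main}
If $\tau$ is complete, then
$|\Omega_\tau|\le(1+o(1))\,e^{2s_\tau}w_\tau e^{\Psi(A_0)+\kappa}$. If $\tau$ is
also tame, then $|\Omega_\tau|\sim w_\tau e^{\Psi(A_0)+\kappa}$.
\end{theorem}

Let $\beta(d)=1+(d-1)\log(1-1/d)=\frac1{2d}+\frac1{6d^2}+O(d^{-3})$. Stirling's
formula gives, for $d\ge2$,
\begin{equation}\label{Eq:Step}
 \Psi(d)-\Psi(d-1)=\log\bigl((n-1)!!\,(d/n)^{n/2}\bigr)
 +\frac n2\beta(d)+\frac14-\frac1{12n}+O(n^{-3}).
\end{equation}

We start with crude bounds. By the Kahn--Lov\'asz theorem (see \cite{AF}), a
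graph with positive degrees $d_x$ has at most $\prod_x(d_x!)^{1/(2d_x)}$ perfect
matchings. Hence
\begin{equation}\label{Eq:KL}
 N_j(A)\le\binom\ell j(d!)^{(n-j)/(2d)} .
\end{equation}
Multiplying these bounds, the number of ways to remove layers of prescribed
types from a host of degree $d$ until the degree is $d'$ is at most
\begin{equation}\label{Eq:Crude}
 e^{O(n\log^2n)}\,(d!/d'!)^{n/2}\,e^{-n(d-d')/2}.
\end{equation}
Put $V_k=(D!/(D-k)!)^{n/2}e^{-nk/2}$. Note that
$e^{\Psi(A_0)-\Psi(A_k)}=V_ke^{O(n\log n)}$ for $k<D$, and
$e^{\Psi(A_0)}=V_De^{O(n\log n)}$.

A host is \emph{quasirandom} if
\begin{enumerate}
\item[(Q1)] $\|B\|\le n^{1/2}\log^2n$,
\item[(Q2)] $|\tr B^4-2n^3p^2(1-p)^2|\le n^{11/4}\log^2n$,
\item[(Q3)] $|\tr((B^\circ)^2\Pi^\circ)|\le n^{3/2}\log^2n$ for every layer $\Pi$.
\end{enumerate}
A member of $\Omega_\tau$ is \emph{good} if, for every sum $A$ of some of its
layers, both $A$ and $A_0-A$ are quasirandom. The set $\Omega_\tau^*$ of good
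sequences is invariant under permutations of layers of equal type.

\begin{lemma}\label{Lm:Good}
If $\tau$ has length $k$, then
$|\Omega_\tau\setminus\Omega_\tau^*|\le e^{-n\log^3n}V_k$.
\end{lemma}
\begin{proof}
Let $A$ be a random symmetric matrix whose entries on and above the diagonal are
independent Bernoulli variables of mean $p$, and let $B=A-pJ$. Write
$\Pi^\circ=P_+-P_-$ with orthogonal projections $P_\pm$. The functions $\|B\|$,
$(\tr B^4)^{1/4}$ and $\|P_\pm B^\circ\|_F$ are convex and $O(1)$-Lipschitz in
the entries. By Talagrand's inequality \cite{Talagrand}, each differs from its
median by more than $t$ with probability at most $4e^{-\Omega(t^2)}$. Moreover
\[
 \E\|B\|=O(\sqrt n),\qquad \E\tr B^4=2n^3p^2(1-p)^2+O(n^2),
\]
and $\tr((B^\circ)^2\Pi^\circ)=\|P_+B^\circ\|_F^2-\|P_-B^\circ\|_F^2$ has mean
$0$. Take $t=n^{1/2}\log^{7/4}n$ and a union bound over the at most $n!$ layers.
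Then (Q1)--(Q3) fail with probability $e^{-\Omega(n\log^{7/2}n)}$.

Now fix a set of $d$ indices and a host $A$ of degree $d$. By \eqref{Eq:Crude},
applied to $A$ and to $A_0-A$, at most $e^{O(n\log^2n)}\binom Dd^{-n/2}V_k$
members of $\Omega_\tau$ have sum $A$ on these indices. In the independent model
of the matching density, each of $A$ and $A_0-A$ has probability
$e^{O(n\log n)}\binom Dd^{-n/2}$. Sum over the $A$ for which $A$ or $A_0-A$ is
not quasirandom, and over the at most $2^n$ index sets.
\end{proof}

\section{A zero-free disc for hafnians}\label{Sc:Zeros}

Let $W$ be any real symmetric matrix of order $n$. Let $m_k(W)$ be the sum, over
all matchings with $k$ edges, of the products of the corresponding entries. Put
\[
 M_W(t)=\sum_km_k(W)t^k,\qquad\cP_W(z)=\sum_km_k(W)\theta_kz^k,\qquad
 \theta_k=\prod_{i=0}^{k-1}\frac n{n-1-2i}.
\]
Expanding the hafnian gives
\begin{equation}\label{Eq:Haf}
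 \haf(J/n+zW)=(n-1)!!\,n^{-n/2}\,\cP_W(z).
\end{equation}
Write $\log\cP_W(z)=\sum_{r\ge1}\lambda_r(W)z^r$ as a formal series. Then
$\lambda_r(W)$ is a homogeneous polynomial of degree $r$ in the entries of $W$.

\begin{theorem}\label{Th:Zeros}
For every $\eta>0$ there is $\varepsilon>0$ such that the following holds for
large $n$. If $W$ has zero row sums, $\|W\|_\infty\le3$ and $\|W\|\le n^{-\eta}$,
then $\cP_W$ has no zeros in $|z|<n^\varepsilon/50$. Consequently, for every
sufficiently large fixed $K$,
\begin{equation}\label{Eq:Taylor}
 \log\cP_W(z)=\sum_{r\le K}\lambda_r(W)z^r+O(n^{-2})\qquad(0\le z\le2).
\end{equation}
\end{theorem}
\begin{proof}
We first show that $M_W(t)\ne0$ for complex $|t|\le n^\varepsilon$.

\emph{A Gaussian representation.} A complex symmetric matrix $C$ can be written
as $TT^{\mathsf T}$ with $\|T\|^2=\|C\|$. Let $\E_C$ denote expectation with
respect to $\xi=T\gamma$, where $\gamma$ is a standard real Gaussian vector. On
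polynomials, $\E_C$ is given by Wick's formula, so it depends only on $C$, and
$\partial_{C_{xy}}\E_C=\E_C\,\partial_{\xi_x}\partial_{\xi_y}$ for $x\ne y$.
Wick's formula also gives $M_W(t)=\E_{tW}\prod_x(1+\xi_x)$. The entire functions
used below have Taylor series dominated by a multiple of
$\exp(\sum_x|\xi_x|^2)$. So for $\|C\|\le1/4$, identities for polynomials extend
to them by dominated convergence.

Put $i_0=\lceil2/\eta\rceil$, choose $\varepsilon<\eta/(10i_0)$, and let
\[
 C=tW(I+tW)^{-1},\qquad g(\xi)=(1+\xi)e^{-\xi+\xi^2/2}=1+O(\xi^3).
\]
Then $\|C\|\le\sigma:=2n^{-\eta/2}$. Expand $C$ in powers of $tW$. Using
$\|W^i\|_\infty\le3^i$ for $i\le i_0$, and $\|W^i\|_\infty\le\sqrt n\,\|W\|^i$
for $i>i_0$, we get $\|C\|_\infty=O(n^{\eta/10})$.

Take a real orthonormal eigenbasis $v_i$ of $W$, let $c_i$ be the corresponding
eigenvalues of $C$, and realize $\xi$ as $\sum_i\sqrt{c_i}\,\gamma_iv_i$. Then
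$\sum_x\xi_x=0$, because $W$ has zero row sums, and
$\sum_x\xi_x^2=\sum_ic_i\gamma_i^2$. For $u$ small,
\[
 \E\,e^{u\gamma^2/2}(\sqrt u\,\gamma)^h
 =(1-u)^{-1/2}\,\E\bigl(\sqrt{u/(1-u)}\,\gamma\bigr)^h\qquad(h\ge0).
\]
The numbers $c_i/(1-c_i)$ are the eigenvalues of $tW$. Therefore
\begin{equation}\label{Eq:Resum}
 \E_C\prod_xg(\xi_x)=\prod_i(1-c_i)^{-1/2}\cdot M_W(t).
\end{equation}

\emph{A polymer expansion.} We use the forest formula \cite{BK,AR}. If $\Phi$ is
a polynomial in variables $s_{xy}$, one for each pair from a finite set, then
\[
 \Phi(1,\dots,1)=\sum_{\text{forests }\mathcal F}\int_{[0,1]^{\mathcal F}}
 \Bigl(\prod_{xy\in\mathcal F}\partial_{s_{xy}}\Phi\Bigr)(s^{\mathcal F}(u))\,du .
\]
Here $s^{\mathcal F}_{xy}(u)$ is the minimum of $u$ on the path from $x$ to $y$
in $\mathcal F$, or $0$ if there is no path. With ones on the diagonal, the
matrix $s^{\mathcal F}(u)$ is positive semidefinite. Hence the entrywise product
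$C\circ s^{\mathcal F}(u)$ has norm at most $\sigma$.

Let $h=g-1$, expand $\prod_x(1+h(\xi_x))$ over subsets $S$, and apply the formula
to $\E_{C\circ s}\prod_{x\in S}h(\xi_x)$. Each integral factors over the
components of the forest. So the left side of \eqref{Eq:Resum} is the sum of
$\prod_i\varphi(Y_i)$ over all families $\{Y_i\}$ of disjoint nonempty sets,
where
\[
 \varphi(Y)=\sum_{\text{trees }\mathcal T\text{ on }Y}\ \prod_{xy\in\mathcal T}C_{xy}
 \int\E_{C\circ s^{\mathcal T}(u)}\prod_{x\in Y}h^{(\deg_{\mathcal T}x)}(\xi_x)\,du .
\]
By the Koteck\'y--Preiss criterion \cite{KP}, such a sum is nonzero if
$\sum_{Y\ni x}|\varphi(Y)|e^{|Y|}\le1$ for every $x$.

Cauchy's estimate gives $|h^{(i)}(\xi)|=O(i!\,e^{|\xi|^2})$. For $i\le2$ we have
$h^{(i)}(0)=0$, so
\[
 |h^{(i)}(\xi)|=O(|\xi|e^{|\xi|^2})=O(\sigma^{1/2}e^{|\xi|^2/(4\sigma)}).
\]
Let $|Y|=k$. At least $k/2$ vertices of a tree on $Y$ have degree at most $2$,
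and $\E\exp(\sum_{x\in Y}|\xi_x|^2/(4\sigma))\le2^{k/2}$. Thus the integrand is
at most $O(\sigma^{1/4})^k\prod_x(\deg x)!$ in absolute value. For $k\ge2$ there
are at most $4^k$ degree sequences of trees on $k$ labelled vertices. Each has
$\prod\deg x\le2^k$ and belongs to $(k-2)!/\prod(\deg x-1)!$ trees. Summing over
the positions of the vertices, from the leaves inwards, we obtain for all
$k\ge1$
\[
 \sum_{Y\ni x,\ |Y|=k}|\varphi(Y)|\le O(\sigma^{1/4})^k\,\|C\|_\infty^{k-1}
 \le O(n^{-\eta/40})^k .
\]
So the criterion holds, and $M_W(t)\ne0$.

\emph{From $M_W$ to $\cP_W$.} Let $N=n/2$. Szeg\H o's composition theorem
\cite[\S3.4]{RS}, applied to the reversed polynomials, says the following. If
$\sum\binom Nka_kz^k$ and $\sum\binom Nkb_kz^k$ have no zeros in $|z|<R_1$ and
$|z|<R_2$, respectively, then $\sum\binom Nka_kb_kz^k$ has none in $|z|<R_1R_2$.
We use it with $b_k=\theta_k$. Kummer's transformation of
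${}_1F_1(-N;\frac12-N;Nz)$ reads
\[
 \sum_{k=0}^N\binom Nk\theta_kz^k=e^{Nz}\sum_{k\ge0}\binom{2k}k4^{-k}\theta_kz^k .
\]
We have $|\theta_k|\le2^k$ for $k\le N/2$. For $k>N/2$, a product of $k$ distinct
half-integers has modulus at least $k!/4^k$, so $|\theta_k|\le(8e)^k$. Hence the
last series does not vanish in $|z|<1/50$, and the first assertion follows.

Finally, $\lambda_r(W)=-\frac1r\sum\zeta^{-r}$, summed over the at most $N$ zeros
$\zeta$ of $\cP_W$. This gives \eqref{Eq:Taylor}.
\end{proof}

\section{Layers in a dense host}\label{Sc:Dense}

We write $A-U$ for $A$ with the rows and columns in $U$ deleted.

\begin{proposition}\label{Pr:Dense}
Let $A$ be a quasirandom host of degree $d\ge m$, and let $j$ be even.
\begin{enumerate}
\item[(i)] There is $h(A)=O(1)$ such that, for every set $U$ of size
$j\le\log^2n+4$,
\[
 \haf(A-U)=(n-j-1)!!\,p^{(n-j)/2}\,e^{h(A)+\Ot(1/n)}.
\]
\item[(ii)] If $j\le\min(\ell,\log^2n)$ then, reading $j/\ell$ as $0$ when $j=0$,
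\begin{multline*}
 \log N_j(A)=\log\binom\ell j+\frac{j^2}{4n}+\Psi(d,\ell)-\Psi(d-1,\ell-j)\\
 -\frac{X(A)}{6d^3}+\Ot(n^{-5/4}+n^{-1/2}j/\ell).
\end{multline*}
\item[(iii)] If $\log^2n<j\le\ell$ then
$N_j(A)\le\binom\ell j\exp(\Psi(d,\ell)-\Psi(d-1,\ell-j)+j)$.
\end{enumerate}
\end{proposition}

Along a sequence of layers we have $\sum j_i/\ell_{i-1}=O(\log n)$, so the error
terms in (ii) add up to $o(1)$.

\begin{proof}
Put $a=1/p-1$. The entries of $W$ are $a/n$ and $-1/n$. Each row has sum $0$, sum
of squares $a/n$, and sum of cubes $a(a-1)/n^2$. Let $Z$ be $W-U$ with the
diagonal changed to $Z_{xx}=W_{xx}+\sum_{u\in U}W_{xu}$. Then $Z$ has zero row
sums. The diagonal does not affect hafnians, so \eqref{Eq:Haf} gives
\[
 \haf(A-U)=(n-j-1)!!\,p^{(n-j)/2}\,\cP_Z\bigl(n/(n-j)\bigr).
\]
The entries of $Z$ are $\Ot(1/n)$, and $\|Z\|_F=O(1)$, $\|Z\|=\Ot(n^{-1/2})$.
Theorem \ref{Th:Zeros} applies, and we only need a bounded number of Taylor
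coefficients.

Apply Wick's formula to the formal identity
$M_Z(t)=\E_{tZ}\exp\sum_x\log(1+\xi_x)$. It yields the usual expansion
\[
 \log M_Z(t)=\sum_\Gamma\frac{t^{e(\Gamma)}}{|\mathrm{Aut}\,\Gamma|}\,
 \hom(\Gamma,Z)\prod_{v\in\Gamma}(-1)^{\deg v-1}(\deg v-1)!
\]
over connected multigraphs with at least one edge. Loop edges are allowed,
automorphisms act on half-edges, and
$\hom(\Gamma,Z)=\sum_\psi\prod_{uv}Z_{\psi(u)\psi(v)}$ is a sum over all maps
$\psi$ from the vertices of $\Gamma$ to the indices of $Z$.

A graph with a vertex of degree $1$ contributes $0$. A graph with at least two
more edges than vertices contributes $\Ot(n^{-2})$. The remaining graphs are
cycles and subdivisions of the theta, figure-eight and dumbbell graphs. The
entries of $Z^i$ are $\Ot(1/n)$ for $i\le2$ and $\Ot(n^{-3/2})$ for $i\ge3$, and
$\|Z^i\|_F=\Ot(n^{-1/2})$ for $i\ge2$. Consequently each of the following
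contributes $\Ot(n^{-3/2})$: a cycle of length at least $5$; a theta graph other
than the triple edge, by Cauchy--Schwarz; a figure-eight with a cycle of length
at least $3$; a dumbbell, by the bound on $\|Z\|$ applied to its bar. Thus, up to
$\Ot(n^{-3/2})$ in each coefficient,
\[
 \log M_Z(t)=\sum_{i=1}^4\frac{(-t)^i}{2i}\tr Z^i+\frac{t^3}3\sum_{x,y}Z_{xy}^3
 -\frac34\sum_x\bigl(tZ_{xx}-t^2(Z^2)_{xx}\bigr)^2 .
\]
Put $S=-\tr Z$, $Q=\|Z^\circ\|_F^2$ and $R=\sum_xZ_{xx}^2$. Padded with zeros,
$Z$ is within $\Ot(n^{-1/2})$ of $W$ in the Frobenius norm, so (Q2) gives
$\tr Z^4=2a^2/n+\Ot(n^{-5/4})$. The diagonal entries of $(W^\circ)^3$ are
$\Ot(n^{-3/2})$, so $\tr Z^3=X(A)/d^3-3aS/n+\Ot(n^{-3/2})$. Also
$(Z^2)_{xx}=a/n+\Ot(n^{-2})$. Hence, up to $\Ot(n^{-5/4})$ in each coefficient,
\[
 \log M_Z(t)=\frac S2t+\Bigl(\frac Q4-\frac R2\Bigr)t^2
 +\Bigl(\frac{a(a-1)}{3n}-\frac{aS}n-\frac{X(A)}{6d^3}\Bigr)t^3-\frac{a^2}{2n}t^4 .
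\]
Passing from $M_Z(t)$ to $\cP_Z(tn/(n-j))$ multiplies the coefficient of $t^k$ by
$1+(jk+k^2)/n+\Ot(n^{-2})$. With $\delta=t\,d/dt$, this adds
$(j\,\delta\mu+(\delta\mu)^2+\delta^2\mu)/n$ to $\mu=\log M_Z$. In this
correction we may replace $\mu$ by $St/2+at^2/4$, since
$X(A)/d^3=\Ot(n^{-1/2})$. Therefore
\begin{multline}\label{Eq:Expansion}
 \log\cP_Z\Bigl(\frac n{n-j}\Bigr)=\frac S2+\frac Q4-\frac R2-\frac{X(A)}{6d^3}\\
 +\frac1n\Bigl(\frac{j(S+a)}2+\frac{S^2-2aS+2S}4+\frac{a^2}{12}+\frac{2a}3\Bigr)
 +\Ot(n^{-5/4}).
\end{multline}
Let $\Lambda=\{x:A_{xx}=1\}$ and $\Delta=\sum_xW_{xx}^2=(\ell a^2+n-\ell)/n^2$.
Up to $\Ot(n^{-2})$, with $u,v$ running over $U$,
\begin{align*}
 S&=1-\ell/d+2\sum_uW_{uu}+\sum_{u\ne v}W_{uv},\qquad Q=a-\Delta-2ja/n,\\
 R&=\Delta+ja/n+\sum_{u\ne v}(W^2)_{uv}+\frac2d\sum_u(W1_\Lambda)_u .
\end{align*}
All terms that depend on $U$ are $\Ot(1/n)$. This proves (i).

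For (ii), note that $N_j(A)$ is the sum of $\haf(A-U)$ over the $j$-subsets $U$
of $\Lambda$, and that $W_{uu}=a/n$ on $\Lambda$. We have
$|1_\Lambda^{\mathsf T}W^i1_\Lambda|\le\ell\|W\|^i$. So the averages over $U$ of
the last sum in $S$ and the last two terms in $R$ are $\Ot(n^{-1/2}j/\ell)$. As
these terms are $\Ot(1/n)$, averaging commutes with the exponential up to a
factor $1+\Ot(n^{-2})$. Substituting into \eqref{Eq:Expansion}, the logarithm of
the average of $\cP_Z(n/(n-j))$ is
\begin{equation}\label{Eq:Average}
 \frac n{4d}+\frac n{12d^2}+\frac14-\frac1{12n}
 -\frac{\ell-j}{2d}-\frac\ell{4d^2}+\frac{\ell^2}{4nd^2}-\frac{j\ell}{2nd}
 -\frac{X(A)}{6d^3},
\end{equation}
with the error stated in (ii). Now (ii) follows from \eqref{Eq:Step}, from
$(n-j-1)!!=(n-1)!!\,n^{-j/2}\exp(j^2/(4n)+\Ot(n^{-2}))$, and from Taylor
expansion of the terms of $\Psi$ that involve $\ell$.

For (iii), we have
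$\Psi(d,\ell)-\Psi(d-1,\ell-j)=\frac{n-j}2\log d-\frac n2+O(1)$, while
\eqref{Eq:KL} gives
$\log\bigl(N_j(A)/\binom\ell j\bigr)\le\frac{n-j}2(\log d-1)+O(\log n)$.
\end{proof}

\section{Removing layers at random}\label{Sc:Greedy}

\begin{lemma}\label{Lm:Triangles}
Let $A$ be a quasirandom host of degree $d\ge m$. Every layer $\Pi\le A$
satisfies $X(A-\Pi)-X(A)=\Ot(n^{3/2})$. If $\Pi$ is chosen uniformly among the
layers of a type $j\le\min(\ell,\log^2n)$, then $X(A-\Pi)$ has mean
$(1-3/d)X(A)+\Ot(n^{1/2})$ and variance $\Ot(n^2)$.
\end{lemma}
\begin{proof}
Removing $\Pi$ replaces $B^\circ$ by $B^\circ-\Pi^\circ+E$, where $E=(J-I)/n$ has
trace norm less than $2$. The matrix $(\Pi^\circ)^2$ is diagonal and
$\tr(\Pi^\circ)^3=0$. Hence, with $Y=(B^\circ)^2$,
\[
 X(A-\Pi)=X(A)-3\tr\bigl(Y(\Pi^\circ-E)\bigr)+\Ot(n^{1/2}).
\]
The first claim follows from (Q1) and (Q3).

Condition on the set $U$ of fixed points of $\Pi$. By Proposition
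\ref{Pr:Dense}(i), an edge of $A-U$ lies in $\Pi$ with probability
$1/d+\Ot(n^{-2})$, and two disjoint edges do so with probability
$1/d^2+\Ot(n^{-3})$. Each row of $Y$ has Euclidean norm $\Ot(n)$, and hence
absolute sum $\Ot(n^{3/2})$. So the conditional mean of $\tr(Y(\Pi^\circ-E))$ is
\[
 \tr(YB^\circ)/d+\Ot(n^{1/2})=X(A)/d+\Ot(n^{1/2}),
\]
where the error includes the edges that meet $U$. The indicators of two edges
have covariance $O(1/n)$, $O(n^{-2})$ or $\Ot(n^{-3})$, according as the edges
are equal, adjacent or disjoint. By Cauchy--Schwarz the conditional variance is
$\Ot(\|Y\|_F^2/n)=\Ot(n^2)$. Averaging over $U$ finishes the proof.
\end{proof}

After the removal of at most $d_0$ layers of type $0$ from $A_0$, the host has
$\|B\|\le d_0+1$. It is therefore quasirandom, and $X=O(nd_0^3)$. By Proposition
\ref{Pr:Dense}(ii) and \eqref{Eq:Step}, there are $e^{\Theta+o(1)}$ sequences of
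$d_0$ disjoint layers of type $0$, where
\begin{equation}\label{Eq:Theta}
 \Theta:=\Psi(A_0)-\Psi(A_{d_0})=d_0\log(n-1)!!-d_0(d_0-1)/4+o(1).
\end{equation}

The \emph{greedy process} for $\tau$ chooses $\Pi_i$ uniformly among the layers
of type $j_i$ in $A_{i-1}$. It stops early if $A_{i-1}$ is not quasirandom or
has no such layer. For a sequence of layers, let $\Xi=\max_i|X(A_i)|$.

\begin{proposition}\label{Pr:Greedy}
Let $\tau$ have length $k$, where $d_0\le k\le D-m$, and let its first $d_0$
entries be zero.
\begin{enumerate}
\item[(i)] For each choice of the first $d_0$ layers, the sum of
$\exp(\Xi/n^{1.9})$ over the members of $\Omega_\tau^*$ that begin with them is
at most $(1+o(1))\,e^{2s_\tau}w_\tau e^{\Psi(A_{d_0})-\Psi(A_k)}$.
\item[(ii)] If $\tau$ is tame, then
$|\Omega_\tau^*|\sim|\Omega_\tau|\sim w_\tau e^{\Psi(A_0)-\Psi(A_k)}$, and the
output of the greedy process is within $o(1)$ of uniform on $\Omega_\tau$ in
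total variation.
\end{enumerate}
\end{proposition}
\begin{proof}
Run the greedy process from $A_{d_0}$. Write $d_i=D-i$ in this proof, for $i>0$,
and consider
\[
 n^3X(A_i)/\bigl(d_i(d_i-1)(d_i-2)\bigr),
\]
frozen if the process stops. By Lemma \ref{Lm:Triangles}, this is the sum of a
martingale $M_i$ starting at $0$ and a term that is $\Ot((1+s_\tau)n^{3/2})$. The
steps with $j_i>\log^2n$ are put entirely into the second term. The increments of
$M_i$ are $\Ot(n^{3/2})$, with conditional variance $\Ot(n^2)$. For $t=n^{-1.6}$
we therefore have $\E e^{\pm2tM_k}\le2$, and Doob's inequality gives
$\E\exp(t\max_i|M_i|)=O(1)$. By Jensen's inequality,
\begin{equation}\label{Eq:Moment}
 \E\exp(2\Xi/n^{1.9})\le(1+o(1))e^{s_\tau}.
\end{equation}
By Proposition \ref{Pr:Dense}, the reciprocal of the probability of a good
continuation is at most
\[
 e^{s_\tau}w_\tau\exp\bigl(\Psi(A_{d_0})-\Psi(A_k)+O(\Xi/n^2)+o(1)\bigr).
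\]
Together with \eqref{Eq:Moment}, this proves (i). Summing (i) over the first
$d_0$ layers, and using Lemma \ref{Lm:Good}, gives the upper bounds in (ii).

Let $\tau$ be tame and run the process from $A_0$. By Proposition
\ref{Pr:Dense}(ii), each trajectory of length $i$ has probability at most
$e^{O(n\log^2n)}/V_i$. By Lemma \ref{Lm:Good}, with probability $1-o(1)$ the
process does not stop early and its output is good. Also $\Xi\le n^{1.8}$ with
probability $1-o(1)$, by the martingale estimate. Every such output has
probability $(1+o(1))w_\tau^{-1}e^{\Psi(A_k)-\Psi(A_0)}$. This gives the rest of
(ii).
\end{proof}

\section{Sparse sums of exchangeable layers}\label{Sc:Sparse}

Throughout this section, $(\Pi_1,\dots,\Pi_{2m})$ is an exchangeable random
sequence of disjoint layers of type $0$. We put $G_d=\Pi_1+\dots+\Pi_d$ and
$W_d=G_d/d-J/n$. We assume that
\begin{enumerate}
\item[(a)] $G_d$ is always quasirandom for $m\le d\le2m$,
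\item[(b)] every value of $(\Pi_1,\dots,\Pi_m)$ has probability at most
$e^{O(n\log^2n)}/V_m$.
\end{enumerate}

\begin{proposition}\label{Pr:Sparse}
With $\chi=\max_{m\le d\le2m}\E|X(G_d)|$, we have
\[
 \sum_{d_0<d\le m}\E\log\haf G_d=\Psi(m)-\Psi(d_0)+o(1)+O(\chi n^{-2}\log n).
\]
\end{proposition}

Let $\phi$ be a homogeneous polynomial of degree $r$ in the entries of a matrix.
Then \emph{$\E\phi(W_d)$ is a polynomial in $1/d$ of degree at most $r$}, for
$1\le d\le2m$. To see this, expand $W_d=d^{-1}\sum_{i\le d}(\Pi_i-J/n)$
multilinearly. By exchangeability, the expectation of a term depends only on
which of its $r$ indices coincide, and a pattern with $b$ distinct indices occurs
$d(d-1)\cdots(d-b+1)$ times. The next lemma exploits this.

\begin{lemma}\label{Lm:Interpolation}
Fix integers $1\le i\le h$. Let $q$ be a polynomial of degree at most $h$ with
$|q(1/d)|\le a$ for $1\le d\le h+1$, and $|q(1/d)|\le b$ for $m\le d\le2m$. Then
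\[
 q(1/d)=O\bigl(ad^{-i}+b(n/d)^{i-1}\bigr)\qquad(1\le d\le2m).
\]
\end{lemma}
\begin{proof}
The coefficients of $q$ are $O(a)$, so the terms of degree at least $i$
contribute $O(ad^{-i})$. The other terms form a polynomial in $n/d$ of degree
less than $i$, which is $O(b+an^{-i})$ for $m\le d\le2m$. Apply Lagrange
interpolation at $i$ well separated values of $n/d$ in this range.
\end{proof}

The following two lemmas supply the values at bounded $d$.

\begin{lemma}\label{Lm:Cycles}
For fixed $d$ and $h$, the expected number of cycles of length at most $h$ in
$G_d$ is $O(\log^2n)$.
\end{lemma}
\begin{proof}
Consider a second model, in which each of $m$ layers is a uniform perfect
matching of the part of $K_n$ not used before. That part has degree at least
$0.9n-1$. Condition such a matching on containing fewer than $n/10$ given edges.
It contains a further edge $uv$ with probability at most $2/n$. Indeed, there are
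at least $n/2$ ways to replace $uv$ and an unconditioned matching edge $u'v'$ by
$uu'$ and $vv'$, and the result determines the original matching. So, given the
past, $d$ consecutive layers contain a given set of $i\le n/10$ edges with
probability at most $(2d/n)^i$.

Split the layers into $\lfloor m/d\rfloor$ blocks of $d$. For each block, let $Z$
be the largest number of edge-disjoint cycles of length at most $h$ in its sum,
truncated at $\lfloor n/(10h)\rfloor$. In the second model, $Z\ge i$ has
probability at most $O(1)^i/i!$ given the past. Hence $\E\exp(\sum Z)=e^{O(n)}$
in that model. By (b) and \eqref{Eq:KL}, the law of $(\Pi_1,\dots,\Pi_m)$ is at
most $e^{O(n\log^2n)}$ times the law of the second model. Jensen's inequality and
exchangeability now give $\E Z=O(\log^2n)$ for the first block of our sequence.
As the degree is bounded, the number of short cycles in the block is $O(Z)$.
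\end{proof}

Let $\varrho=z+\cdots$ be the power series that solves
$\varrho=z+x(1-z)\varrho^2$. Define polynomials $\beta_r(x)$ of degree less than
$r$ by
\[
 \Phi(z,x)=\sum_{r\ge1}\beta_r(x)z^r,\qquad z\,\partial_z\Phi=x\varrho^2 .
\]
Differentiation, using $z=\varrho(1-x\varrho)/(1-x\varrho^2)$, shows that
\[
 \Phi=\varrho+x^{-1}\log(1-x\varrho)-\log(1-x\varrho^2).
\]
For $x=1/d$ with $d$ large, $\varrho=2z/(1+\sqrt{1-4xz(1-z)})$ is analytic and
$O(|z|)$ in $|z|\le\sqrt d/4$. So $\Phi$ is bounded there. At $z=1$ we have
$\varrho=1$ and $\Phi=\beta(d)$. By Cauchy's estimate,
\begin{equation}\label{Eq:Bethe}
 \sum_{r\le K}\beta_r(1/d)=\beta(d)+O(d^{-K/2})\qquad\text{for fixed }K.
\end{equation}

\begin{lemma}\label{Lm:Tree}
Fix $d$ and $r$. If $G$ is a $d$-regular graph with $Y$ cycles of length at most
$2r+1$, then $\lambda_r(G/d-J/n)=\frac n2\beta_r(1/d)+O(1+Y)$.
\end{lemma}
\begin{proof}
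Let
\[
 \rho(t)=\sum_{i\ge1}\rho_it^i=\frac2n\,\frac{tM_G'(t)}{M_G(t)}
 =\frac1n\sum_v\Bigl(1-\frac{M_{G-v}(t)}{M_G(t)}\Bigr).
\]
Iterate the recurrence $M_G/M_{G-v}=1+t\sum_{v'\sim v}M_{G-v-v'}/M_{G-v}$. It
shows that the coefficients of $M_{G-v}/M_G$ up to order $r$ are bounded and
depend only on the ball of radius $r$ around $v$. All but $O(Y)$ of these balls
are trees. On the $d$-regular tree the recurrence gives $1/(1+dtb)$, where
$b=1/(1+(d-1)tb)$. So $\rho_1,\dots,\rho_r$ are within $O(Y/n)$ of the
coefficients of the series $\bar\rho$ with $\bar\rho(0)=0$ and
\begin{equation}\label{Eq:Tree}
 \bar\rho\,(1-\bar\rho/d)=dt\,(1-\bar\rho)^2 .
\end{equation}

Put $u=z/(d(1-z))$, $T_h=\sum_km_k(G)\theta_{k+h}u^k$ and $y_h=T_h/T_0$. By
\eqref{Eq:Haf}, $\cP_{G/d-J/n}(z)=(1-z)^{n/2}T_0$. We have
$\theta_k=(1-(2k+1)/n)\theta_{k+1}$ and $(2k/n)m_k=\sum_i\rho_im_{k-i}$. Therefore
\[
 \Bigl(1-\frac{2h+1}n\Bigr)y_{h+1}=y_h+\sum_{i\ge1}\rho_iu^iy_{h+1+i},\qquad
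 \frac2n\,\frac{u}{T_0}\frac{dT_0}{du}=\sum_{i\ge1}\rho_iu^iy_i .
\]
Together with $y_0=1$, the first relation determines the coefficients of the
$y_h$, by induction on the order in $u$ and then on $h$. Those that we need are
fixed polynomials in $\rho_1,\dots,\rho_r$ and in boundedly many numbers
$(1-(2h+1)/n)^{-1}$. So, at a cost of $O((1+Y)/n)$ in each coefficient, we may
replace $\rho$ by $\bar\rho$ and these numbers by $1$.

The solution is then $y_h=y^h$, where $y(1-\bar\rho(uy))=1$. Substituting $t=uy$
in \eqref{Eq:Tree} shows that $\bar\rho(uy)=\varrho(z,1/d)$. Hence
$\frac2nz\,\partial_z\log\cP$ becomes $(\varrho-z)/(1-z)=\varrho^2/d$, as
required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr:Sparse}]
Fix an even integer $h$. The polynomial $\E\tr W_d^{2h}$ is always at most $n$,
and by (a) it is at most $n^{1-h/2}$ for $m\le d\le2m$. Lemma
\ref{Lm:Interpolation} with $i=h/2$ gives $\E\tr W_d^{2h}=O(nd^{-h/2})$. So
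$\|W_d\|>d^{-1/8}$ with probability $O(nd^{-h/4})$. Since $h$ is arbitrary, for
$d\ge d_0$ Theorem \ref{Th:Zeros} applies to $W_d$, with $\eta=1/1000$, outside
an event whose probability is smaller than any fixed power of $1/n$.

On that event $\lambda_r(W_d)=O(n^r)$. Also $\log\cP_{W_d}(1)=O(n\log n)$,
because $G_d$ has a perfect matching. Thus, for a large fixed $K$,
\begin{equation}\label{Eq:Truncated}
 \E\log\cP_{W_d}(1)=\sum_{r\le K}\E\lambda_r(W_d)+O(n^{-2})\qquad(d_0\le d\le2m).
\end{equation}
Consider the polynomial $q$ given by
\[
 q(1/d)=\sum_{r\le K}\Bigl(\E\lambda_r(W_d)-\frac n2\beta_r(1/d)\Bigr)
 -\frac14+\frac1{12n}.
\]
By Lemmas \ref{Lm:Cycles} and \ref{Lm:Tree}, $q(1/d)=O(\log^2n)$ for $d\le K+1$.
For $m\le d\le2m$, use \eqref{Eq:Truncated}, \eqref{Eq:Bethe}, and
\eqref{Eq:Average} with $\ell=j=0$. They give
$q(1/d)=\Ot(n^{-5/4})+O(\chi/n^3)$. Lemma \ref{Lm:Interpolation} with $i=2$ now
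yields
\[
 q(1/d)=\Ot(d^{-2}+n^{-1/4}d^{-1})+O(\chi n^{-2}d^{-1}).
\]
For $d>d_0$, equations \eqref{Eq:Haf}, \eqref{Eq:Truncated}, \eqref{Eq:Bethe} and
\eqref{Eq:Step} give
\[
 \E\log\haf G_d=\Psi(d)-\Psi(d-1)+q(1/d)+O(n^{-2}).
\]
Sum over $d$.
\end{proof}

\section{The last layers}\label{Sc:Second}

\begin{proposition}\label{Pr:Second}
Summing over all $d_0$-regular graphs $G$ on $\{1,\dots,n\}$,
\[
 \log\sum_Gf(G)^2\le\Theta+\Psi(d_0)+\kappa+o(1).
\]
\end{proposition}
\begin{proof}
Write $d=d_0$ and $h=(d-1)^2$. The sum counts graphs with two proper edge
colourings in $d$ colours. At a vertex $v$, the first colour of an edge
determines the second through a permutation $\pi_v\in S_d$. The edges with colour
pair $\alpha=(a,b)$ form a perfect matching of $U_\alpha=\{v:\pi_v(a)=b\}$.
Conversely, any permutations and any such matchings may be chosen, provided that
no multiple edge arises.

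Let the $\pi_v$ be independent and uniform, and view them as permutation
matrices. Then $N=\sum_v\pi_v$ has entries $N_\alpha=|U_\alpha|$. Put
$\mathcal D=\sum_\alpha N_\alpha\log(dN_\alpha/n)$. Let $q$ be the probability,
given the $\pi_v$, that uniform perfect matchings of the $U_\alpha$ have no
multiple edge; put $q=0$ unless all $N_\alpha$ are even. Since
$(k-1)!!\le\sqrt2\,(k/e)^{k/2}$ for even $k\ge0$,
\[
 \sum_Gf(G)^2\le(d!)^n\,2^{d^2/2}\Bigl(\frac n{ed}\Bigr)^{nd/2}\,
 \E\bigl[e^{\mathcal D/2}q\bigr].
\]
By \eqref{Eq:Theta} and the definition of $\Psi$, it suffices to prove that
\begin{equation}\label{Eq:Goal}
 \E\bigl[e^{\mathcal D/2}q\bigr]\le2^{-h/2}
 \exp\Bigl(\frac{d-1}2+\frac14-\frac{d^2}4+o(1)\Bigr).
\end{equation}

\emph{Large deviations.} Bristiel and Caputo \cite{BC} proved that a nonnegative
$d\times d$ matrix with rows $R_a$ has permanent at most
$\max\{1,d!\,d^{-d/r}\}\prod_a\|R_a\|_r$, for every $r\ge1$. Fix a possible value
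$\nu$ of $N$, take $r=3/2$, and apply this to the matrix with entries
$(d\nu_{ab}/n)^{2/3}$. As $d$ is large, we get
$\E\prod_a(d\nu_{a,\pi(a)}/n)^{2/3}\le1$. By Markov's inequality for the product
of $n$ independent copies, $\Pr(N=\nu)\le e^{-2\mathcal D(\nu)/3}$. So the event
$\mathcal D>d^3$ contributes at most $(n+1)^{d^2}e^{-d^3/6}$ to \eqref{Eq:Goal},
which is negligible.

Call $(\pi_v)$ \emph{typical} if $|U_\alpha\cap U_{\alpha'}|$ is within a factor
$1\pm n^{-1/3}$ of $n/(d(d-1))$ whenever $\alpha$ and $\alpha'$ differ in both
coordinates. By Chernoff's bound, this fails with probability at most
$\exp(-n^{0.3})$. So the atypical choices with $\mathcal D\le d^3$ are negligible
too.

\emph{Multiple edges.} Let $(\pi_v)$ be typical, with all $N_\alpha$ even. Let
$\mathcal S_i$ be the set of systems of matchings with $i$ double edges and no
edge of higher multiplicity. Given a member of $\mathcal S_i$, $i<d^3$, choose
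$\{\alpha,\alpha'\}$ and $\{u,v\}\subseteq U_\alpha\cap U_{\alpha'}$, where $u$
and $v$ are at distance more than $3$ and lie on no double edge. There are
\[
 \tfrac14n^2\bigl(1+O(n^{-1/3})\bigr)-O(nd^5)
\]
choices. In each of the two matchings, replace the edges $uu'$, $vv'$ by $uv$,
$u'v'$. The result lies in $\mathcal S_{i+1}$, and a member of $\mathcal S_{i+1}$
arises in at most $(i+1)(n/d)^2(1+O(n^{-1/3}))$ ways. Hence
$(i+1)|\mathcal S_{i+1}|\ge(d^2/4-o(1))|\mathcal S_i|$. Summing over $i\le d^3$
gives $q\le\exp(-d^2/4+o(1))$.

\emph{A local limit bound.} Let $\mathcal D(\nu)\le d^3$ and $x=\nu-(n/d)J$.
Pinsker's inequality, applied to each row, gives $\|x\|_F^2\le2nd^3$. Hence
$\mathcal D(\nu)=d\|x\|_F^2/(2n)+o(1)$. The covariance of a uniform permutation
matrix is $1/(d-1)$ times the orthogonal projection onto the $h$-dimensional
space of matrices with zero line sums. We use the upper left
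$(d-1)\times(d-1)$ block as coordinates on that space. Let $g$ be the centred
Gaussian density on $\mathbb R^h$ with the same covariance as $N$. We claim that
\begin{equation}\label{Eq:Local}
 \Pr(N=\nu)\le(1+o(1))\,g(x).
\end{equation}

Tilt the law of each $\pi_v$ by $e^{\langle y,\pi_v\rangle}$, where $y=(d-1)x/n$.
The tilted law has density $1+O(d^3/\sqrt n)$ with respect to the uniform one,
and
\[
 n\log\E e^{\langle y,\pi\rangle}=(d-1)\|x\|_F^2/(2n)+O(d^9/\sqrt n).
\]
So $\Pr(N=\nu)$ is $(1+o(1))g(x)/g(0)$ times the tilted probability. The latter
is at most $(2\pi)^{-h}\int|\phi(\vartheta)|^n\,d\vartheta$, where $\phi$ is the
tilted characteristic function of the block and $\vartheta\in[-\pi,\pi]^h$.

Pair each permutation mapping $a\mapsto b$, $d\mapsto d$ with the one obtained by
exchanging these two values. This shows that
$|\phi(\vartheta)|\le1-\Omega(\vartheta_{ab}^2/d^2)$. So the region
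$\max|\vartheta_{ab}|>n^{-0.45}$ contributes at most $\exp(-n^{0.07})$, which is
$o(g(0))$ because $g(0)\ge n^{-h}$. In the remaining region,
\[
 n\log|\phi(\vartheta)|=-\tfrac n2\operatorname{Var}\langle\vartheta,\pi\rangle+o(1),
\]
and the tilted variance is at least $1-O(d^3/\sqrt n)$ times the untilted one.
That region therefore contributes at most $(1+o(1))g(0)$. This proves
\eqref{Eq:Local}.

Only matrices $\nu$ with even entries occur. Changing each coordinate by at most
$1$ changes $g(x)\exp(d\|x\|_F^2/(4n))$ by a factor $1+o(1)$. So the sum of
$\Pr(N=\nu)e^{\mathcal D(\nu)/2}$ over even $\nu$ with $\mathcal D(\nu)\le d^3$
is at most $1+o(1)$ times
\[
 2^{-h}\int g(x)\,e^{d\|x\|_F^2/(4n)}dx
 =2^{-h}\Bigl(1-\frac d{2(d-1)}\Bigr)^{-h/2}
 \sim2^{-h/2}e^{(d-1)/2+1/4}.
\]
Multiplying by the bound for $q$ gives \eqref{Eq:Goal}.
\end{proof}

\section{Counting decompositions}\label{Sc:Count}

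Let $H$ denote Shannon entropy. We use Gibbs' inequality
$H(Z)+\E\phi(Z)\le\log\sum_ze^{\phi(z)}$. With Proposition \ref{Pr:Second}, it
shows that any random sequence of $d_0$ disjoint layers of type $0$ satisfies
\begin{equation}\label{Eq:Gibbs}
 H(\Pi_1,\dots,\Pi_{d_0})+\E\log f(\Pi_1+\dots+\Pi_{d_0})
 \le\Theta+\Psi(d_0)+\kappa+o(1).
\end{equation}

McKay and Wormald \cite{MWor} proved that, for $k/n$ bounded away from $0$ and
$1$, the number of $k$-regular graphs on $n$ labelled vertices is
\[
 \mathrm{Reg}(k)\sim\sqrt2\,e^{1/4}
 \bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{\binom n2}\binom{n-1}k^n,
 \qquad\lambda=\frac k{n-1}.
\]
The right side equals $\exp(\Psi(n-1)-\Psi(k)-\Psi(n-1-k)-\kappa)$. For $d\ge m$,
the difference $\Psi(d,n)-\Psi(d-1)$ is independent of $d$ up to $O(1/n)$. So for
either choice of $A_0$, and for $m\le k\le D-m$,
\begin{equation}\label{Eq:Reg}
 \log\mathrm{Reg}(D-k)=\Psi(A_0)-\Psi(k,\ell_0)-\Psi(D-k)-\kappa+o(1).
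\end{equation}
The hosts $G\le A_0$ of degree $k$ and trace $\ell_0=\tr A_0$ correspond, through
$G\mapsto A_0-G$, to the $(D-k)$-regular graphs.

\begin{proposition}\label{Pr:Typical}
Let $\tau$ be tame of length $k$, where $2m\le k\le D-2m$. Suppose that its first
$2m$ entries are zero and that $\ell_k=0$. Then the sum of a uniform member of
$\Omega_\tau$ is within $o(1)$, in total variation, of a uniform host $G\le A_0$
of degree $k$ and trace $\ell_0$. In particular, almost every such host is the
sum of $(1+o(1))w_\tau e^{\Psi(k,\ell_0)+\kappa}$ members of $\Omega_\tau$.
\end{proposition}
\begin{proof}
Choose $(\Pi_1,\dots,\Pi_k)$ uniformly from $\Omega_\tau^*$, and let
$G_i=\Pi_1+\dots+\Pi_i$. Put $H_0=H(\Pi_1,\dots,\Pi_{d_0})$. Gibbs' inequality,
applied conditionally on the first $d_0$ layers, and Proposition
\ref{Pr:Greedy}(i) give
\[
 \log|\Omega_\tau^*|+\E\Xi/n^{1.9}\le H_0+\log w_\tau+\Psi(A_{d_0})-\Psi(A_k)+o(1).
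\]
By Proposition \ref{Pr:Greedy}(ii), this says that
$H_0\ge\Theta+\E\Xi/n^{1.9}-o(1)$. But $H_0\le\Theta+o(1)$. Therefore
$\E\Xi=o(n^{1.9})$, and \eqref{Eq:Gibbs} gives
\[
 \E\log f(G_{d_0})\le\Psi(d_0)+\kappa+o(1).
\]
The centred off-diagonal parts of $G_i$ and $A_i$ add up to $0$ or to $(J-I)/n$.
So $X(G_i)=-X(A_i)+\Ot(n)$, and $\E|X(G_i)|=o(n^{1.9})$ for all $i$.

Given $G_k$, reveal the layers in the order $\Pi_k,\Pi_{k-1},\dots$. The chain
rule gives
\[
 H(\Pi_1,\dots,\Pi_k\mid G_k)\le\sum_{m<i\le k}\E\log N_{j_i}(G_i)
 +\sum_{d_0<d\le m}\E\log\haf G_d+\E\log f(G_{d_0}).
\]
By Proposition \ref{Pr:Dense}(ii), the first sum is
$\log w_\tau+\Psi(k,\ell_0)-\Psi(m)+o(1)$; the binomial coefficients multiply to
the same multinomial coefficient as in $w_\tau$. The first $2m$ layers are
exchangeable and satisfy (a). They satisfy (b) by \eqref{Eq:Crude}, since
$|\Omega_\tau^*|\ge V_ke^{-O(n\log n)}$. So the second sum is
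$\Psi(m)-\Psi(d_0)+o(1)$, by Proposition \ref{Pr:Sparse}. Thus the conditional
entropy is at most $\log w_\tau+\Psi(k,\ell_0)+\kappa+o(1)$. Subtracting it from
$\log|\Omega_\tau^*|$ and using \eqref{Eq:Reg}, we obtain
\[
 H(G_k)\ge\log\mathrm{Reg}(D-k)-o(1).
\]
By Pinsker's inequality, $G_k$ is within $o(1)$ of uniform. Since
$|\Omega_\tau^*|\sim|\Omega_\tau|$, the same holds under the uniform law on
$\Omega_\tau$. Hence almost every host is the sum of
$(1+o(1))|\Omega_\tau|/\mathrm{Reg}(D-k)$ sequences, and this is the stated
number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
Order the types so that the first $2m$ and the last $2m$ are zero.

\emph{The lower bound.} Let $\tau$ be tame, and let $\tau'$ consist of its first
$D-2m$ entries. Then $|\Omega_\tau|$ is the sum, over all $2m$-regular graphs
$G$, of $f(G)$ times the number of members of $\Omega_{\tau'}$ with sum $A_0-G$.
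Apply Proposition \ref{Pr:Typical} to $\tau'$, and also to $J-I$ with $2m$ zero
types. For almost every $G$ the two factors are asymptotic to
$e^{\Psi(2m)+\kappa}$ and $w_\tau e^{\Psi(D-2m,\ell_0)+\kappa}$. By
\eqref{Eq:Reg},
\[
 |\Omega_\tau|\ge(1-o(1))\,w_\tau e^{\Psi(A_0)+\kappa}.
\]

\emph{The upper bound.} Let $\tau$ be any complete sequence. By Lemma
\ref{Lm:Good} it suffices to bound $|\Omega_\tau^*|$. We may assume that
$|\Omega_\tau^*|\ge e^{\Psi(A_0)+\kappa}$, since $w_\tau\ge1$. Choose a member of
$\Omega_\tau^*$ uniformly. Now let $G_d=A_{D-d}$ be the sum of the \emph{last}
$d$ layers, and let $\Xi=\max_{i\le D-m}|X(A_i)|$. By the chain rule,
\begin{multline*}
 \log|\Omega_\tau^*|\le H(\Pi_1,\dots,\Pi_{d_0})
 +H(\Pi_{d_0+1},\dots,\Pi_{D-m}\mid\Pi_1,\dots,\Pi_{d_0})\\
 +\sum_{d_0<d\le m}\E\log\haf G_d+\E\log f(G_{d_0}).
\end{multline*}
By exchangeability, $G_{d_0}$ has the law of $\Pi_1+\dots+\Pi_{d_0}$. So
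\eqref{Eq:Gibbs} bounds the first and last terms together by
$\Theta+\Psi(d_0)+\kappa+o(1)$. By Gibbs' inequality and Proposition
\ref{Pr:Greedy}(i), the second term is at most
\[
 2s_\tau+\log w_\tau+\Psi(A_{d_0})-\Psi(m)-\E\Xi/n^{1.9}+o(1).
\]
The last $2m$ layers satisfy (a) and (b) as before, and $\chi\le\E\Xi$. So the
third term is at most $\Psi(m)-\Psi(d_0)+o(1)+O(n^{-2}\log n)\,\E\Xi$. The total
coefficient of $\E\Xi$ is negative, and the remaining terms add up to
$2s_\tau+\log w_\tau+\Psi(A_0)+\kappa+o(1)$.
\end{proof}

\section{Enumeration of commutative loops}\label{Sc:Enumeration}

Permutations of the symbols act freely on symmetric latin squares of order $n$,
and each orbit has one square with first row $1,\dots,n$. So there are $n!\,L(n)$
symmetric latin squares. In such a square, the cells that hold a given symbol
form a symmetric permutation matrix.

\subsection{One-factorizations}
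Take $A_0=J-I$. Theorem \ref{Th:Main} gives
$(n-1)!\,F(n)\sim e^{\Psi(n-1)+\kappa}$, which is Theorem \ref{Th:F}.

For Theorem \ref{Th:Random}, choose $c<\varepsilon/3$. Part (i) is Proposition
\ref{Pr:Typical}, divided by $d!$. For (ii), first let $k=n-1-2m$. A $k$-tuple
with complement $G$ begins a random ordered one-factorization with probability
$f(G)/((n-1)!\,F(n))$. By Proposition \ref{Pr:Typical}, $G$ is nearly uniform for
a uniform $k$-tuple, so $f(G)\sim e^{\Psi(2m)+\kappa}$ for almost all $k$-tuples.
By Proposition \ref{Pr:Greedy}(ii) and Theorem \ref{Th:F}, their probability is
asymptotically the uniform one. This proves (ii) for this $k$.

For smaller $k$, compare both laws with the greedy process, whose law for a
shorter sequence is a marginal of its law for a longer one. Proposition
\ref{Pr:Greedy}(ii) applies when $k\ge d_0$. For $k<d_0$ every trajectory has
asymptotically the same probability, by Proposition \ref{Pr:Dense}(ii).

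\subsection{Odd orders}
If $n$ is odd, every symbol occurs an odd number of times on the diagonal, hence
exactly once. Joining each diagonal position to a new vertex turns the square
into an ordered one-factorization of $K_{n+1}$, and this is a bijection. So
$L(n)=F(n+1)$, and the formula for $L(n)$ follows from Theorem \ref{Th:F}.

\subsection{Even orders}
Take $A_0=J$. Then $n!\,L(n)$ is the sum of $|\Omega_\tau|$ over the complete
sequences $\tau$. Let $j_1,\dots,j_n$ be independent, each equal to an even
number $j\ge0$ with probability $\omega^j/(j!\cosh\omega)$. Their mean is
$\omega\tanh\omega=1$ and their variance is $\omega^2$. Since
$\cosh\omega/\omega=\sinh\omega$, a complete sequence has
\[
 w_\tau=n!\,(\sinh\omega)^n\,\Pr(\tau)\,\exp\Bigl(\sum_ij_i^2/(4n)\Bigr).
\]
By the local limit theorem on the lattice $2\mathbb Z$, the random sequence is
complete with probability $(1+o(1))\sqrt{2/(\pi n)}/\omega$.

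For a complete sequence, $\sum j_i^2/(4n)\le(\log^2n+s_\tau)/4$. Moreover
\[
 \E[e^{3s_\tau};\,s_\tau>0]\le
 \Bigl(1+\sum_{j>\log^2n}(e^3\omega)^j/j!\Bigr)^n-1\le e^{-\log^2n}.
\]
So the sequences that are not tame are negligible, even with the factor
$e^{2s_\tau}$ of Theorem \ref{Th:Main}. By Hoeffding's inequality, the tame
sequences with $|\sum j_i^2/n-1-\omega^2|>n^{-1/4}$ have probability at most
$\exp(-n^{1/3})$, and are negligible too. Therefore
\[
 L(n)\sim\sqrt{2/(\pi n)}\;\omega^{-1}(\sinh\omega)^n\,
 e^{(1+\omega^2)/4}\,e^{\Psi(n,n)+\kappa},
\]
which is the formula of Theorem \ref{Th:L}.

\subsection{Isomorphism classes}
The fixed points of a nonidentity automorphism form a proper subloop, so there
are at most $n/2$ of them. Such an automorphism fixes at most $n^2/8+O(n)$
unordered pairs, and hence has at most $5n^2/16+O(n)$ orbits on unordered pairs.
One product from each orbit determines the loop. So at most $n^{5n^2/16+O(n)}$ of
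the $L(n)=n^{(1/2+o(1))n^2}$ tables have a nonidentity automorphism. Burnside's
lemma gives $\mathcal C(n)\sim L(n)/(n-1)!$, and Theorem \ref{Th:L} is proved.

Table \ref{Tb:Check} compares the formula with the exact counts of
\cite{KO,MWan}. These counts play no part in the proof.

\begin{table}[ht]
\caption{The number $L(n)$, rounded, and its ratio to the formula of Theorem
\ref{Th:L}.}\label{Tb:Check}
\[
 \begin{array}{c|c|c}
 n&L(n)&\text{ratio}\\ \hline
 10&1.300\cdot10^{14}&0.980\\
 11&2.523\cdot10^{17}&1.006\\
 12&2.210\cdot10^{24}&0.990\\
 13&9.876\cdot10^{28}&1.003
 \end{array}
\]
\end{table}

\section{Earlier work and concluding remarks}\label{Sc:Remarks}

Bounds on $F(n)$ go back to Cameron \cite{Cameron}. The best earlier estimate
that we know is $F(n)=((1+o(1))n/e^2)^{n^2/2}$. For the upper bound see Linial
and Luria \cite{LL}. The lower bound is due to Keevash \cite{Keevash} and to
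Ferber, Jain and Sudakov \cite{FJS}. McLeod \cite{McLeod} counted $k$-tuples of
disjoint perfect matchings asymptotically for $k=o(n^{5/6})$, a range that
Proposition \ref{Pr:Greedy} extends to $k\le(1-\varepsilon)n$. We know of no
earlier asymptotic formula for symmetric latin squares of either parity.

Counting one layer at a time is the classical approach to latin rectangles. It
was carried to $o(n^{6/7})$ rows by Godsil and McKay \cite{GM}, and recently to
$o(n)$ rows by Li \cite{Li}, with the help of cluster expansions. In that
bipartite setting the van der Waerden inequality bounds the number of extensions
from below. There is no such bound here, since a regular graph need not have a
perfect matching. Triangles and the diagonal are further features of the
symmetric problem.

Several of the tools are borrowed. Deriving \eqref{Eq:Taylor} from a zero-free
disc is Barvinok's method \cite{Barvinok}. Koehler and Leung \cite{KL} study
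large zero-free regions for permanents of random matrices. The forest formula and
the convergence criterion are standard in statistical mechanics \cite{BK,AR,KP}.
The comparison with an independent model in Lemma \ref{Lm:Good} follows the idea
used for latin squares by Kwan and Sudakov \cite{KS}. The recurrence in Lemma
\ref{Lm:Tree} is that of Heilmann and Lieb \cite{HL}, and $\beta(d)$ is the
familiar Bethe term for perfect matchings. For fixed degree, the second moment of
the number of one-factorizations was studied by Molloy, Robalewska, Robinson and
Wormald \cite{MRRW}. Entropy bounds for designs appear in \cite{LL}.

Finally, the loops built by the method of \cite{DV} are rare among those counted
here. A commutative nilpotent loop of order $n>1$ is determined, up to
isomorphism, by a prime $q$, a commutative loop of order $n/q$, and a symmetric
cocycle with values in $\mathbb Z_q$. So there are at most $n^{n^2/8+O(n)}$ of
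them, while $\mathcal C(n)=n^{(1/2+o(1))n^2}$.

\end{document}
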